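\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{mathpazo}
\usepackage{fullpage}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Cube}{{\mathcal C}}
\newcommand{\maps}{\colon\thinspace}
\newcommand{\SL}[2]{\mathrm{SL}_{#1} #2}
\newcommand{\gp}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\SO}{SO}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{requirement}[subsection]{Requirement}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title{Irreducible ascending HNN extensions of free groups inside hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

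\begin{abstract}
We prove that every arithmetic lattice of simplest type in $\Isom(\H^n)$, $n \geq 4$, has a convex cocompact subgroup which is a strictly ascending HNN extension of a finitely generated free group by a fully irreducible endomorphism. Thus each such lattice contains a finitely generated free group conjugate to a proper subgroup of itself, which is impossible when $n = 3$. The example of Calegari and Dunfield in $\SL{2}{\C}$ is indiscrete and reducible; there is a discrete and irreducible one in $\mathrm{SL}_2$ of the Hurwitz quaternions. The construction starts with two hyperbolic 3-manifolds that cross along a surface, and cuts and reglues them to get a hyperbolic free-by-cyclic group. We then deform the fibration of this group, in a finite cover, until it becomes strictly ascending.
\end{abstract}

\maketitle

\section{Introduction}

An injective endomorphism $\psi$ of a group $H$ determines the \emph{ascending HNN extension}
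\[
H *_\psi = \gp{ H, s \mid s^{-1} h s = \psi(h) \text{ for } h \in H },
\]
which is \emph{strictly ascending} when $\psi(H) \neq H$. For $H$ free, $\psi$ is \emph{fully irreducible} if no positive power of it sends a nontrivial proper free factor into a conjugate of itself. Answering a question of Drutu and Sapir \cite{DS}, Calegari and Dunfield \cite{CD} found a strictly ascending HNN extension of a free group of rank $6$ inside $\SL{2}{\C}$. They point out two limitations of their example. Its endomorphism preserves a free product decomposition, and Sapir asked whether this can be avoided. It is also indiscrete, and this cannot be avoided: by work of Ohshika and Potyagailo \cite{OP} and the tameness theorem, no finitely generated nonelementary discrete subgroup of $\Isom(\H^3)$ is conjugate to a proper subgroup of itself.

Irreducible examples are now known to be linear, in an unspecified dimension \cite{HW, Agol13}; see also \cite{Button}. A recent preprint \cite{PC} finds a free group conjugate to a proper subgroup of itself inside a convex cocompact subgroup of $\Isom(\H^d)$ for some $d$. We show that both limitations disappear already in dimension four, and that they do so inside every lattice of the standard kind.

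\begin{theorem}\label{main}
Let $\Gamma$ be an arithmetic lattice of simplest type in $\Isom(\H^n)$, where $n \geq 4$. Then $\Gamma$ has a convex cocompact subgroup which is a strictly ascending HNN extension of a finitely generated nonabelian free group by a fully irreducible endomorphism.
\end{theorem}

Lattices of simplest type are those defined by quadratic forms. They include all arithmetic lattices when $n$ is even, and all noncocompact arithmetic lattices. In particular the theorem applies to $\mathrm{SL}_2$ of the Hurwitz quaternions, whose torsion-free subgroups of finite index are such lattices in $\Isom(\H^5)$. If $H$ is the free group in the theorem, then $\H^n/H$ is an isometric cover of itself of infinite degree. The bound $n \geq 4$ is sharp by \cite{OP}. Sapir's question for $\SL{2}{\C}$ itself is not settled here; see Remark~\ref{complex}.

The construction is given in the rest of this section, assuming one lemma about free-by-cyclic groups and one property of $\Gamma$.

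\subsection{Surfaces in hyperbolic 3-manifolds}\label{surfaces}

Let $M$ be a closed orientable hyperbolic 3-manifold, and let $S \leq \pi_1(M)$ be a quasiconvex subgroup which is the fundamental group of a closed orientable surface $\Sigma$ of genus at least two. Say that $M$ is \emph{prepared} if
\begin{enumerate}
\item $S$ is represented by an embedding of $\Sigma$ in $M$,
\item $\pi_1(M)$ retracts onto $S$, and
\item some homomorphism from $\pi_1(M)$ onto a nonabelian free group kills $S$.
\end{enumerate}
These conditions pass to finite covers whose fundamental group contains $S$, and some such cover satisfies them. Indeed, quasiconvex subgroups of $\pi_1(M)$ are separable and are virtual retracts \cite{Agol13, HagW}. There is a quasiconvex subgroup $S * F_2$ by \cite{Arz}, and a retraction onto it gives (2) and (3). Separability of $S$ then gives (1) by Scott's criterion \cite{Scott}.

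Suppose $M$ is prepared. Any surface homologous to $\Sigma$ has a component which the retraction maps to $\Sigma$ with nonzero degree. So $\Sigma$ is nonseparating and minimizes the Thurston norm in its class. Cut $M$ along $\Sigma$ to get a connected manifold $N$, and write $\partial N = \partial_- N \sqcup \partial_+ N$. Herrmann \cite{Herr} proved that cutting along a norm minimizing surface gives a pair with vanishing $L^2$-Betti numbers:
\begin{equation}\label{taut}
b_i^{(2)}(N, \partial_- N) = 0 \quad \text{for all } i.
\end{equation}
By (3), there is a surjection $\pi_1(M) \to (\Z/2)^2$ killing $S$. It is nontrivial on $\pi_1(N)$, since killing $\pi_1(N)$ leaves a cyclic group. Hence $N$ has a connected double cover $\widehat N$ in which $\partial_- N$ has two lifts $I_1, I_2$ and $\partial_+ N$ has two lifts $O_1, O_2$. The pair $(\widehat N, I_1 \cup I_2)$ also satisfies \eqref{taut}.

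\subsection{The construction}

All we need from the discrete group $\Gamma \leq \Isom(\H^n)$ is the following, which is verified for the lattices of Theorem~\ref{main} in Section~\ref{examples}.

\begin{requirement}\label{req}
There are subgroups $A, B \leq \Gamma$, each isomorphic to the fundamental group of a closed orientable hyperbolic 3-manifold, such that $S = A \cap B$ is the fundamental group of a closed orientable surface $\Sigma$ of genus at least two, and $A$, $B$ and $S$ are convex cocompact.
\end{requirement}

Passing to finite index subgroups containing $S$, we may take $A = \pi_1(M)$ and $B = \pi_1(M')$ with $M$ and $M'$ prepared. When two convex cocompact subgroups of a discrete group have an intersection which is separable in each, they have finite index subgroups containing that intersection which generate their amalgam over it, and this amalgam is convex cocompact \cite[\S5]{BC}; compare \cite{Gitik}. So we may also assume that
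\[
\Lambda = \gp{A, B} = A *_S B = \pi_1(M \cup_\Sigma M')
\]
is convex cocompact. Then $\Lambda$ is a hyperbolic amalgam of virtually special groups along a quasiconvex subgroup, so it is virtually special \cite[Theorem 13.3]{Wise}.

Let $N$ and $N'$ be $M$ and $M'$ cut along $\Sigma$, and let $\widehat N$ be as in \ref{surfaces}. Each boundary component of $\widehat N \sqcup N'$ is identified with $\Sigma$. Form a space $Y$ by gluing
\[
I_1 \text{ to } O_1, \qquad \partial_- N' \text{ to } O_1, \qquad I_2 \text{ to } \partial_+ N'.
\]
Thus three sheets meet along $O_1$, and nothing is glued to $O_2$. As a graph of aspherical spaces with $\pi_1$-injective edge spaces, $Y$ is aspherical. We claim that its fundamental group has three properties.

\emph{It is a convex cocompact subgroup of $\Gamma$.} Regard $M \cup_\Sigma M'$ as a graph of spaces in which four sheets meet along $\Sigma$. The natural map $Y \to M \cup_\Sigma M'$ is a covering on $\widehat N$ and on $N'$, and along each glued surface it sends distinct sheets to distinct sheets. It therefore embeds the universal cover $\widetilde Y$ as a subtree of spaces in that of $M \cup_\Sigma M'$, and so $\pi_1(Y) \leq \Lambda$. A geodesic which leaves $\widetilde Y$ through a lift of $\Sigma$ can return only through the same lift. These lifts are uniformly quasiconvex, so $\widetilde Y$ is quasiconvex.

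\emph{It has cohomological dimension at most two.} Triangulate $Y$. Since $\widehat N$ is connected, all of its tetrahedra can be collapsed, starting from a triangle of $O_2$. The triangles of $\partial_+ N'$ are then free faces, so all the tetrahedra of $N'$ can be collapsed too.

\emph{Its $L^2$-Betti numbers vanish.} Put $Z = \widehat N \sqcup N'$ and $\partial_- Z = I_1 \cup I_2 \cup \partial_- N'$. Map $Y$ to the circle so that $O_1$, $O_2$ and $\partial_+ N'$ go to the base point and each component of $Z$ goes once around, starting from $\partial_- Z$. The associated $k$-fold cyclic cover $Y_k$ is made of copies $Z_1, \dots, Z_k$ of $Z$, each attached along $\partial_- Z$ to the previous one. Let $R$ be the image of $\partial_- Z_1$ in $Y_k$. The pieces are $\pi_1$-injective, so by \eqref{taut} and excision the pair $(R \cup Z_1 \cup \dots \cup Z_{k-1}, R)$ has vanishing $L^2$-Betti numbers with respect to $\pi_1(Y_k)$. Hence $k \, b_i^{(2)}(Y) = b_i^{(2)}(Y_k)$ is at most the number of cells in $R$ and $Z_k$. This bound is independent of $k$, so $b_i^{(2)}(Y) = 0$.

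As a subgroup of $\Lambda$, the group $\pi_1(Y)$ is virtually RFRS \cite{Agol08}. By Kielak's theorem \cite[\S5]{Kielak}, an infinite, finitely generated, virtually RFRS group with cohomological dimension at most two and vanishing $L^2$-Betti numbers virtually maps onto $\Z$ with kernel of type $\mathrm{FP}_2(\Q)$. Such a kernel has rational cohomological dimension at most one \cite[\S5]{Bieri}, and here it is torsion-free, so it is free \cite{Dun}. Thus $\pi_1(Y)$ is virtually the mapping torus of an automorphism of a nontrivial finitely generated free group. The automorphism is \emph{atoroidal}, meaning that no nontrivial conjugacy class is periodic, because $\Lambda$ contains no $\Z^2$.

Among the nontrivial free factors with periodic conjugacy class, choose $F$ of least rank. The first return automorphism $\phi$ of $F$ is fully irreducible and atoroidal. Its mapping torus $G = F \rtimes_\phi \Z$ is quasiconvex in $\pi_1(Y)$, since closest point projection to the cosets of $F$ gives a coarse Lipschitz retraction \cite[proof of Theorem 4.2]{DKM}. So $G$ is convex cocompact. The next lemma is proved in Section~\ref{proof}.

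\begin{lemma}\label{lemma}
Let $G = F \rtimes_\phi \Z$, where $\phi$ is a fully irreducible atoroidal automorphism of a nontrivial finitely generated free group. Then $G$ has a finitely generated free subgroup $H$ and an element $s$ with $s^{-1} H s \subsetneq H$.
\end{lemma}

Choose such a pair $(H, s)$ with $H$ of least rank, and let $\psi(h) = s^{-1} h s$. The group $H$ is nonabelian because $G$ is hyperbolic. No nonzero power of $s$ normalizes $H$, so none lies in $K = \bigcup_n s^n H s^{-n}$, and therefore $\gp{H, s} \cong H *_\psi$. By a theorem of Mutanguha \cite{Mut}, every subgroup of $G$ which is an ascending HNN extension of a nontrivial finitely generated free group has finite index. In particular $\gp{H, s}$ is convex cocompact.

Suppose that $\psi^k(H_0) \leq c H_0 c^{-1}$ for some $k \geq 1$, some $c \in H$, and some nontrivial proper free factor $H_0$ of $H$. Then $t = s^k c$ satisfies $t^{-1} H_0 t \leq H_0$, and $\gp{H_0, t}$ is an ascending HNN extension of $H_0$. It too has finite index in $G$, so $\bigcup_n t^n H_0 t^{-n}$ has finite index in $K$. As $K$ is not finitely generated, $t^{-1} H_0 t \neq H_0$. This contradicts the choice of $H$, so $\psi$ is fully irreducible. Theorem~\ref{main} is thus reduced to Lemma~\ref{lemma} and Requirement~\ref{req}.

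\begin{remark}\label{complex}
The three sheets of $Y$ need a fourth dimension, and we do not know whether $\pi_1(Y)$ embeds in $\SL{2}{\C}$. An irreducible example in $\SL{2}{\C}$ with algebraic entries would be indiscrete at each archimedean place by \cite{OP}. It would also be indiscrete at each finite place, where torsion-free discrete groups are free. It would be discrete in a product of finitely many of these groups, so its existence is close to the open question of Benoist recalled in \cite{Tso}.
\end{remark}

\begin{remark}
The fiber $F$ has the same limit set as $G$, which is a Menger curve \cite{KK}. So $F$ is geometrically infinite, while its finitely generated subgroups of infinite index are convex cocompact \cite{Mitra, MjRafi}. The Menger curve is not planar, so no finitely generated subgroup of $F$ is a quasiconformal deformation of a geometrically infinite subgroup of $\Isom(\H^3)$. Groups of this kind are requested in \cite[Problem 2.10]{Kap}, and we obtain them in every lattice of Theorem~\ref{main}.
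\end{remark}

\subsection{Sources}

The closest earlier work on these lattices is that of Sun \cite{Sun1, Sun2}, who used amalgams of 3-manifold subgroups to show that they are not subgroup separable. The cyclic cover argument above is L\"uck's argument for mapping tori \cite{Luck}. Leary, Niblo and Wise \cite{LNW} first found a hyperbolic free-by-cyclic group which is also strictly ascending. Lemmas~\ref{section} and \ref{strict} below are versions of results of Dowdall, Kapovich and Leininger \cite{DKL}, which go back to Fried \cite{Fried}; we give direct proofs of the statements we need.

\section{Proof of the lemma}\label{proof}

Each of $\phi$ and $\phi^{-1}$ gives a semiflow on a 2-complex with fundamental group $G$. A cohomology class which is positive on the closed orbits of one semiflow expresses $G$ virtually as an ascending HNN extension, and the extension is strict if the class only just fails to be negative on the closed orbits of the other. For a surface bundle the two semiflows have the same closed orbits. We show that here they do not, and then use a hyperplane in a finite cover to build a class that tells them apart.

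\subsection{Semiflows}\label{flows}

The group $G$ is hyperbolic \cite{Brink}. Let $f \maps \Delta \to \Delta$ be a train track representative of $\phi$ \cite{BH}, metrized so that $f$ stretches every edge uniformly by some $\lambda > 1$. Every iterate of $f$ is an immersion on each edge, and a high enough iterate maps each edge over all of $\Delta$.

Let $X$ be the universal cover of the mapping torus of $f$. It consists of trees $X_n$, for $n \in \Z$, joined by rectangles $e \times [0,1]$. The words \emph{vertex} and \emph{edge} will refer to these trees. Flowing for unit time gives maps $\sigma \maps X_n \to X_{n+1}$ commuting with $G$. Define $\tau \maps G \to \Z$ by $g X_n = X_{n + \tau(g)}$, so that $F = \ker \tau$.

Call $g$ a \emph{period} of $X$ if $\tau(g) > 0$ and $\sigma^{\tau(g)} x = g x$ for some point $x$ in one of the trees. If $x$ can be taken to be a vertex, then $g$ is a \emph{vertex period}. The $\gp{g}$-translates of the flow segment from $x$ to $gx$ form a \emph{periodic line}. Periodic lines are quasigeodesics with uniform constants, because the level changes at unit speed along them.

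In the same way $\phi^{-1}$ gives a complex $X'$ with stretch factor $\lambda'$. We index its trees so that $g X'_n = X'_{n + \tau(g)}$. Then its time one map is $\sigma' \maps X'_n \to X'_{n-1}$, and its periods have $\tau < 0$. Every statement about $X$ holds for $X'$ with $\tau$ replaced by $-\tau$.

Now let $G_1 \leq G$ have finite index, and let $u \maps G_1 \to \R$ be a homomorphism. A \emph{height} for $u$ is a continuous function $h \maps X \to \R$ with $h(gx) = h(x) + u(g)$ for $g \in G_1$. Form the finite directed graph whose nodes are the $G_1$-orbits of edges, with an arrow from $[e]$ to $[e']$ for each edge $e'$ of $\sigma(e)$. A directed cycle of length $k$ gives an edge $e$ and $g \in G_1$ with $ge \subset \sigma^k(e)$. Then $g^{-1} \sigma^k$ has a fixed point in $e$, so $g$ is a period. The periods coming from the finitely many simple cycles are called \emph{basic}.

The orbit of a point traces out a directed path, and any such path decomposes into simple cycles and a remainder of bounded length. So if $\epsilon \geq 0$ and $u(g) \geq \epsilon \tau(g)$ for all basic periods $g$, there is a constant $C$ with
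\begin{equation}\label{drift}
h(\sigma^n x) \geq h(x) + \epsilon n - C \quad \text{for all $n \geq 0$ and all $x$ in the trees.}
\end{equation}
It follows that $u(g) \geq \epsilon \tau(g)$ for every period $g \in G_1$.

\begin{lemma}\label{section}
Suppose that $u \maps G_1 \to \Z$ is positive on all periods of $X$ in $G_1$, and let $K = \ker u$. Then there are a finitely generated free group $H \leq K$ and $s \in G_1$ such that $s^{-1} H s \leq H$ and $K = \bigcup_{n \geq 0} s^n H s^{-n}$.
\end{lemma}

\begin{proof}
We may assume $u$ is onto. Take a height $h_0$ which is linear on edges. By \eqref{drift}, there is an $N$ with $h_0 \circ \sigma^N \geq h_0 + 1$ on the trees. Set $h = \frac{1}{N} \sum_{i=0}^{N-1} h_0 \circ \sigma^i$ on the trees, and extend it affinely along each flow segment from $x$ to $\sigma x$. This is a height which is piecewise linear on edges and increases along the flow at speed at least $1/N$. After adding a generic constant, it takes integer values at only finitely many points of each edge. Then each level set $\Theta_n = h^{-1}(n)$ meets each rectangle in finitely many arcs and points. So $\Theta_n$ is a graph, on which $K$ acts freely and cocompactly. The flow defines $K$-equivariant retractions $r_n \maps \{h \leq n\} \to \Theta_n$.

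Applying $r_1$ and then an element with $u = -1$ gives a self-map of the finite set of $K$-orbits of components of $\Theta_0$. This map has a periodic point. So there are a component $\Theta$ of $\Theta_0$ and $s \in G_1$, with $u(s) = m > 0$, such that $r_m(\Theta) \subset s \Theta$. Hence $r_{nm}(\Theta) \subset s^n \Theta$ for all $n \geq 0$. Let $H$ be the stabilizer of $\Theta$ in $K$. It preserves $r_m(\Theta)$, and so it preserves $s \Theta$; that is, $s^{-1} H s \leq H$. Given $k \in K$, a path from $\Theta$ to $k \Theta$ lies in $\{h \leq nm\}$ for some $n$. Applying $r_{nm}$ shows that $k s^n \Theta = s^n \Theta$, so $k \in s^n H s^{-n}$.

It remains to see that $H$ is free. It is the quotient of the finitely generated free group $\Pi = \pi_1(\Theta/H)$ by $\pi_1(\Theta)$. The map $s^{-1} r_m \maps \Theta \to \Theta$ induces an endomorphism $\alpha$ of $\Pi$ covering an injective endomorphism of $H$. So $\ker \alpha^n \leq \pi_1(\Theta)$ for all $n$. Conversely, a loop in $\Theta$ bounds a disc in some $\{h \leq nm\}$, and is then killed by $\alpha^n$. Thus $\pi_1(\Theta) = \bigcup_n \ker \alpha^n$. The ranks of the free groups $\alpha^n(\Pi)$ are eventually constant, and these groups are Hopfian, so the kernels stabilize. Hence $H \cong \alpha^n(\Pi)$ for large $n$.
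\end{proof}

\begin{lemma}\label{strict}
Suppose that $u \maps G_1 \to \Z$ is nonnegative on all periods of $X$ in $G_1$, is positive on the vertex periods among them, and vanishes on some period. Then $\ker u$ is not finitely generated.
\end{lemma}

\begin{proof}
Assume that $u$ is onto and that $K = \ker u$ is finitely generated, and let $h$ be a height. Then $h^{-1}[0,1]$ lies in a connected subcomplex on which $K$ acts cocompactly. Taking unions of translates of it, we find a constant $C_1$ such that, for every $\ell$, any two points of $\{h \geq \ell\}$ are joined by a path in $\{h \geq \ell - C_1\}$.

Let $g$ be a period with $u(g) = 0$, and let $x$ be a corresponding point. Then $h$ is bounded on the forward orbit of $x$, and $x$ lies in the interior of an edge $[p,q]$. The orbits of the vertices $p$ and $q$ are eventually periodic modulo $G_1$, so $h(\sigma^n p)$ and $h(\sigma^n q)$ tend to infinity. Given $\ell$, choose $n$ so that $\sigma^n p$ and $\sigma^n q$ are joined by a path in $\{h \geq \ell - C_1\}$, and flow this path forward into a single tree. By \eqref{drift} with $\epsilon = 0$, the result is a path from $\sigma^N p$ to $\sigma^N q$ in $\{h \geq \ell - C_2\}$, where $C_2$ does not depend on $\ell$. This path contains the geodesic $\sigma^N[p,q]$, and hence the point $\sigma^N x$. For large $\ell$ this is absurd.
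\end{proof}

\subsection{Comparing the closed orbits}

For $g \in G \setminus \{1\}$, let $\partial g$ be the unordered pair of its fixed points in $\partial G$. Say that $\gamma$ is \emph{approximated} by a subset $\E$ of $G \setminus \{1\}$ if $\partial \gamma$ lies in the closure of $\{\partial g \mid g \in \E\}$.

We will use the limit tree $T'$ of $X'$. Scale the metric on $X'_n$ by $(\lambda')^n$, so that $\sigma'$ is isometric on edges, and let $T'$ be the metric direct limit of these trees under $\sigma'$. It is an $\R$-tree on which $g \in G$ acts as a homothety of ratio $(\lambda')^{\tau(g)}$, and $F$ acts with dense orbits. There is a continuous equivariant map $\pi \maps \bigcup_n X'_n \to T'$ with $\pi \circ \sigma' = \pi$ and $\pi(X'_0) = T'$. Define $T$ from $X$ in the same way. These are the attracting and repelling trees of $\phi$.

Levitt and Lustig \cite{LL} defined a map $Q \maps \partial F \to \overline{T'} \cup \partial T'$, where $\overline{T'}$ is the metric completion. It is characterized as follows \cite{CHL}: if $v_j \in F$ converge to $\xi \in \partial F$, then $v_j z \to Q(\xi)$ in the observers' topology for every $z \in T'$. Closed balls are closed in that topology. So, approximating $z$ by points of $T'$,
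\begin{equation}\label{Qmap}
\text{if $v_j \to \xi$ and $v_j z \to z_\infty$ metrically, with $z, z_\infty \in \overline{T'}$, then $Q(\xi) = z_\infty$.}
\end{equation}
The tree is \emph{of surface type} if each of its points has at least two preimages under $Q$. Coulbois and Hilion \cite{CH} proved that one of $T$ and $T'$ is of surface type exactly when the other is geometric. If both are geometric, then $\phi$ is induced by a pseudo-Anosov map of a surface with boundary \cite[Corollary 9.3]{Gui}. Since $\phi$ is atoroidal, $T$ and $T'$ are not both of surface type. Exchanging $\phi$ and $\phi^{-1}$ if necessary, we assume from now on that $T'$ is not.

\begin{lemma}\label{differ}
Let $\E$ consist of all periods of $X$ and all vertex periods of $X'$. Then some period of $X'$ is not approximated by $\E$.
\end{lemma}

\begin{proof}
Suppose they all are. We fix $y \in X'_0$ and find two preimages of $\pi(y)$ under $Q$, which is a contradiction. Distances between points of $X$ and $X'$ are measured using a fixed coarsely equivariant quasi-isometry.

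We first claim that there is a constant $D$ such that, for each $n \geq 0$, some $x_n \in X_{-n}$ satisfies
\begin{equation}\label{shadow}
d\big(x_n, (\sigma')^n y\big) \leq D \quad \text{and} \quad d(\sigma^n x_n, y) \leq D.
\end{equation}
Let $e$ be an edge containing $y$. Only finitely many periodic lines through vertices pass near $e$, and the forward orbits of distinct points of $e$ diverge. So only finitely many points of $e$ have forward orbits which stay within a given distance of such a line. Periodic points are dense in $e$. We can therefore choose a periodic point $y^*$, outside this finite set, whose orbit stays within distance $1$ of that of $y$ up to time $n$. By hypothesis, periodic lines of elements of $\E$ fellow travel arbitrarily long segments of the periodic line of $y^*$, with a uniform constant. By the choice of $y^*$, those that do so for long enough are lines in $X$. Nearby points have nearby levels, so the point of such a line at level $-n$ satisfies \eqref{shadow}.

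Next take an edge $e_0$ of $X_{-N}$, for $N$ large, and let $[p,q] = \sigma^N(e_0) \subset X_0$. This path contains a lift of every edge of $\Delta$ at distance at least $1$ from both of its ends. Also $p$ and $q$ project to periodic vertices of $f$. So there are $a, b \in G$ with $\tau(a) = \tau(b) = k > 0$ such that $\sigma^k p = ap$ and $\sigma^k q = bq$. For $n = jk$, choose $g_j \in G$ with $\tau(g_j) = -n$ such that $x_n$ lies in $g_j[p,q]$ at distance at least $1$ from the ends. The elements
\[
v_j = g_j a^j \quad \text{and} \quad w_j = g_j b^j
\]
lie in $F$, and $\sigma^n(g_j[p,q])$ is the geodesic $[v_j p, w_j q]$ in $X_0$. It contains $\sigma^n x_n$ at distance at least $\lambda^n$ from each end. By \eqref{shadow}, the points $\sigma^n x_n$ stay in a bounded subset of $X_0$. So along a subsequence $v_j \to \xi$ and $w_j \to \eta$ for distinct $\xi, \eta \in \partial F$.

Let $z \in \overline{T'}$ be the fixed point of the homothety $a$. By \eqref{shadow}, the points $g_j^{-1} (\sigma')^n y$ stay in a bounded subset of $X'_0$. Their images under $\pi$ are the points $g_j^{-1} \pi(y)$, which therefore stay within some distance $C$ of $z$. Thus
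\[
d\big(v_j z, \pi(y)\big) = d\big(g_j z, \pi(y)\big) \leq C (\lambda')^{-jk},
\]
and $Q(\xi) = \pi(y)$ by \eqref{Qmap}. The same argument with $b$ gives $Q(\eta) = \pi(y)$.
\end{proof}

\subsection{Separating them in a finite cover}

The group $G$ acts freely and cocompactly on a CAT(0) cube complex $\Cube$ \cite{HW}, and its quasiconvex subgroups are separable \cite{Agol13, HagW}. Give $\Cube$ its CAT(0) metric, and write $\|g\|$ for translation length.

\begin{lemma}\label{sparse}
Let $\E \subset G \setminus \{1\}$ be invariant under conjugation, and suppose that $\gamma \neq 1$ is not approximated by $\E$. Then there is an $m \geq 1$ with the following property. For every $R > 0$ there are a finite index subgroup $G_1$ containing $\gamma^m$ and a homomorphism $\omega \maps G_1 \to \Z$ such that $\omega(\gamma^m) = 1$ and $|\omega(g)| \leq \|g\|/R$ for all $g \in \E \cap G_1$.
\end{lemma}

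\begin{proof}
Let $\alpha$ be an axis of $\gamma$. Choose a hyperplane $W$ which separates two points of $\alpha$, and a point $p \in \alpha \cap W$. The distance to $W$ is convex along $\alpha$, so it tends to infinity in both directions. By hyperbolicity, the Gromov products $(x | y)_p$ with $x \in \alpha$ and $y \in W$ are bounded by a constant $c$.

Consider concatenations of three or more geodesic segments with Gromov product at most $c$ at each corner. The local-to-global principle gives constants $L$ and $D$ such that, if all segments but the first and last have length at least $L$, then the concatenation has distinct endpoints and lies within Hausdorff distance $D$ of the geodesic joining them.

By residual finiteness, $\Stab(W)$ has a finite index subgroup $P$ which preserves the sides of $W$ and whose nontrivial elements move $p$ at least $L$. Choose $m$ so that $m \|\gamma\| \geq L$, and so that no segment of $\alpha$ of length $m \|\gamma\|$ lies in the $D$-neighborhood of an axis of an element of $\E$. This is possible because $\gamma$ is not approximated by $\E$. Let $J = \gp{P, \gamma^m}$. An element of $J \setminus P$ can be written
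\[
j = s_0 \gamma^{m n_1} s_1 \cdots \gamma^{m n_k} s_k,
\]
with $k \geq 1$, all $n_i \neq 0$, all $s_i \in P$, and $s_1, \dots, s_{k-1}$ nontrivial. Any $x \in W$ and $y \in jW$ are joined by the concatenation with corners $s_0 p,\ s_0 \gamma^{m n_1} p,\ s_0 \gamma^{m n_1} s_1 p,\ \dots,\ j s_k^{-1} p$. Its segments lie alternately in translates of $W$ and of $\alpha$, so the principle applies. We conclude that:
\begin{enumerate}
\item $J$ is quasiconvex;
\item $jW$ is disjoint from $W$ for $j \in J \setminus P$;
\item no axis of an element of $\E$ meets two distinct $J$-translates of $W$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(4)] the only $J$-translates of $W$ which meet $\alpha$ are the $\gamma^{mn} W$ for $n \in \Z$.
\end{enumerate}
For if another one met $\alpha$, then after translating by a power of $\gamma^m$ we would have $y \in \alpha \cap jW$ with $j$ as above and $s_0 \neq 1$. The concatenation from $y$ through $p, s_0 p, \dots, j s_k^{-1} p$ and back to $y$ would violate the principle.

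We may assume $R \geq m \|\gamma\|$. As $P$ acts cocompactly on $W$, the elements $g \in G$ with $d(W, gW) \leq R$ form finitely many double cosets $PgP$. By (1), there is a finite index subgroup $G_1 \geq J$ which misses those not contained in $J$. Thus
\[
g \in G_1 \text{ and } d(W, gW) \leq R \quad \text{imply} \quad g \in J.
\]
By (2), the $G_1$-translates of $W$ are disjoint or equal, and can be co-oriented invariantly. Let $\omega(g)$ be their signed intersection number with a path from a base point to its image under $g$. This is a homomorphism $G_1 \to \Z$.

A $G_1$-translate of $W$ which meets $\alpha$ is within $R$ of some $\gamma^{mn} W$, so it is a $J$-translate. By (4), $\omega(\gamma^m) = 1$ for the right choice of co-orientation. By (3), an axis of $g \in \E \cap G_1$ meets distinct $G_1$-translates of $W$ only at points more than $R$ apart. Hence $n |\omega(g)| \leq n \|g\|/R + O(1)$ as $n \to \infty$, which gives the required bound.
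\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma}]
Take $\E$ and a period $\gamma$ of $X'$ as in Lemma~\ref{differ}, and take $m$ from Lemma~\ref{sparse}. Put $k = -\tau(\gamma^m) > 0$. Since flow lines have bounded speed, there is a constant $\kappa$ with $\|g\| \leq \kappa |\tau(g)|$ for all periods $g$ of $X$ or $X'$. Apply Lemma~\ref{sparse} with $R > k \kappa$, and consider the homomorphisms
\[
u_t = \tau + t \omega \maps G_1 \to \R, \qquad 0 \leq t \leq k.
\]
For $g \in \E \cap G_1$ we have $|t \omega(g)| < |\tau(g)|$. So every $u_t$ is positive on the periods of $X$ in $G_1$, and negative on the vertex periods of $X'$ in $G_1$.

Now $u_0$ is negative on all periods of $X'$, while $u_k(\gamma^m) = 0$. By \ref{flows}, $u_k$ is not negative on all the basic periods of $X'$ for $G_1$. Hence there is a least $t \in (0, k]$ for which $u_t$ vanishes on one of them. This $t$ is rational; let $u$ be a positive multiple of $u_t$ with integer values. By \ref{flows} again, $u$ is nonpositive on all periods of $X'$ in $G_1$.

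Lemma~\ref{strict}, applied to $X'$ and $-u$, shows that $\ker u$ is not finitely generated. Lemma~\ref{section}, applied to $X$ and $u$, gives a finitely generated free group $H$ with $s^{-1} H s \leq H$ and $\ker u = \bigcup_n s^n H s^{-n}$. So $s^{-1} H s \neq H$.
\end{proof}

\section{Examples}\label{examples}

Let $\Gamma$ be an arithmetic lattice of simplest type in $\Isom(\H^n)$, with $n \geq 4$. Thus there are a totally real number field $k$ and a quadratic form $q$ on $k^{n+1}$, of signature $(n,1)$ at one real place and definite at the others, such that $\Gamma$ is commensurable with the integer points of the orthogonal group of $q$. Passing to a subgroup of finite index, we assume that $\Gamma$ is a torsion-free group of such integer points. Signatures below refer to the distinguished place.

We first find a subspace $V \subset k^{n+1}$ of signature $(3,1)$ on which $q$ is anisotropic. If $k \neq \Q$, any subspace of this signature will do, since a conjugate of $q$ is definite. If $k = \Q$, restrict $q$ to a subspace of signature $(4,1)$. The restriction is isotropic by Meyer's theorem. So there is a positive definite ternary form $q_0$ such that the restriction is equivalent to $\gp{c, -c} \oplus q_0$ for every $c \in \Q^\times$. By Hilbert reciprocity, $q_0$ is anisotropic over some $\Q_p$, and it then fails to represent one square class of $\Q_p^\times$. For a positive rational $c$ in that class, $\gp{-c} \oplus q_0$ is an anisotropic subform of signature $(3,1)$.

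Next choose $U \subset V$ of signature $(2,1)$. Since $n \geq 4$, there is a vector $w \in U^\perp$ lying in neither $V$ nor $V^\perp$. Reflection in $w$ fixes $U$ and takes $V$ to a different anisotropic subspace $V'$, with $V \cap V' = U$. Regard the special orthogonal group of each subspace as acting trivially on its orthogonal complement, and set
\[
A = \Gamma \cap \SO(V), \qquad B = \Gamma \cap \SO(V'), \qquad S = A \cap B = \Gamma \cap \SO(U).
\]
These are torsion-free arithmetic groups of anisotropic forms. By the Godement compactness criterion, they act cocompactly on totally geodesic copies of $\H^3$, $\H^3$ and $\H^2$, and they preserve orientation there. So $\Gamma$ satisfies Requirement~\ref{req}, and Theorem~\ref{main} is proved.

\begin{remark}
Requirement~\ref{req} passes to larger discrete groups. So the conclusion of Theorem~\ref{main} also holds for any hyperbolic manifold, arithmetic or not, which contains an immersed totally geodesic arithmetic manifold of simplest type and dimension at least four. We do not know whether it holds for every lattice in $\Isom(\H^n)$ with $n \geq 4$.
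\end{remark}

\begin{thebibliography}{99}

\bibitem{Agol08} I.~Agol, Criteria for virtual fibering, \emph{J. Topol.} 1 (2008).

\bibitem{Agol13} I.~Agol, The virtual Haken conjecture, with an appendix by I.~Agol, D.~Groves and J.~Manning, \emph{Doc. Math.} 18 (2013).

\bibitem{Arz} G.~Arzhantseva, On quasiconvex subgroups of word hyperbolic groups, \emph{Geom. Dedicata} 87 (2001).

\bibitem{BC} M.~Baker and D.~Cooper, A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds, \emph{J. Topol.} 1 (2008).

\bibitem{BH} M.~Bestvina and M.~Handel, Train tracks and automorphisms of free groups, \emph{Ann. of Math.} 135 (1992).

\bibitem{Bieri} R.~Bieri, \emph{Homological dimension of discrete groups}, second edition, Queen Mary College Mathematical Notes, 1981.

\bibitem{Brink} P.~Brinkmann, Hyperbolic automorphisms of free groups, \emph{Geom. Funct. Anal.} 10 (2000).

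\bibitem{Button} J.~O. Button, Strictly ascending HNN extensions of finite rank free groups that are linear over $\Z$, arXiv:1302.5370.

\bibitem{CD} D.~Calegari and N.~M. Dunfield, An ascending HNN extension of a free group inside $\SL{2}{\C}$, \emph{Proc. Amer. Math. Soc.} 134 (2006).

\bibitem{CH} T.~Coulbois and A.~Hilion, Botany of irreducible automorphisms of free groups, \emph{Pacific J. Math.} 256 (2012).

\bibitem{CHL} T.~Coulbois, A.~Hilion and M.~Lustig, Non-unique ergodicity, observers' topology and the dual algebraic lamination for $\R$-trees, \emph{Illinois J. Math.} 51 (2007).

\bibitem{DKM} F.~Dahmani, S.~Krishna M~S and J.~P. Mutanguha, Hyperbolic hyperbolic-by-cyclic groups are cubulable, arXiv:2306.15054.

\bibitem{DKL} S.~Dowdall, I.~Kapovich and C.~Leininger, McMullen polynomials and Lipschitz flows for free-by-cyclic groups, \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{DS} C.~Drutu and M.~Sapir, Non-linear residually finite groups, \emph{J. Algebra} 284 (2005).

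\bibitem{Dun} M.~J. Dunwoody, Accessibility and groups of cohomological dimension one, \emph{Proc. London Math. Soc.} 38 (1979).

\bibitem{Fried} D.~Fried, The geometry of cross sections to flows, \emph{Topology} 21 (1982).

\bibitem{Gitik} R.~Gitik, Ping-pong on negatively curved groups, \emph{J. Algebra} 217 (1999).

\bibitem{Gui} V.~Guirardel, C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005); English version, arXiv:math/0407206.

\bibitem{HW} M.~F. Hagen and D.~T. Wise, Cubulating hyperbolic free-by-cyclic groups: the irreducible case, \emph{Duke Math. J.} 165 (2016).

\bibitem{HagW} F.~Haglund and D.~T. Wise, Special cube complexes, \emph{Geom. Funct. Anal.} 17 (2008).

\bibitem{Herr} G.~Herrmann, Sutured manifolds and $\ell^2$-Betti numbers, \emph{Q. J. Math.} 74 (2023).

\bibitem{Kap} M.~Kapovich, Kleinian groups in higher dimensions, in \emph{Geometry and dynamics of groups and spaces}, Progr. Math. 265, Birkh\"auser, 2008.

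\bibitem{KK} M.~Kapovich and B.~Kleiner, Hyperbolic groups with low-dimensional boundary, \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

\bibitem{Kielak} D.~Kielak, Residually finite rationally solvable groups and virtual fibring, \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem{LNW} I.~J. Leary, G.~A. Niblo and D.~T. Wise, Some free-by-cyclic groups, in \emph{Groups St Andrews 1997 in Bath, II}, Cambridge Univ. Press, 1999.

\bibitem{LL} G.~Levitt and M.~Lustig, Irreducible automorphisms of $F_n$ have north-south dynamics on compactified outer space, \emph{J. Inst. Math. Jussieu} 2 (2003).

\bibitem{Luck} W.~L\"uck, $L^2$-Betti numbers of mapping tori and groups, \emph{Topology} 33 (1994).

\bibitem{Mitra} M.~Mitra, On a theorem of Scott and Swarup, \emph{Proc. Amer. Math. Soc.} 127 (1999).

\bibitem{MjRafi} M.~Mj and K.~Rafi, Algebraic ending laminations and quasiconvexity, \emph{Algebr. Geom. Topol.} 18 (2018).

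\bibitem{Mut} J.~P. Mutanguha, Irreducibility of a free group endomorphism is a mapping torus invariant, \emph{Comment. Math. Helv.} 96 (2021).

\bibitem{OP} K.~Ohshika and L.~Potyagailo, Self-embeddings of Kleinian groups, \emph{Ann. Sci. \'Ecole Norm. Sup.} 31 (1998).

\bibitem{Scott} P.~Scott, Subgroups of surface groups are almost geometric, \emph{J. London Math. Soc.} 17 (1978).

\bibitem{Sun1} H.~Sun, NonLERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups, arXiv:1608.04816.

\bibitem{Sun2} H.~Sun, Geometrically finite amalgamations of hyperbolic 3-manifold groups are not LERF, arXiv:1705.03498.

\bibitem{Tso} K.~Tsouvalas, Nonarchimedean discrete groups and quasi-isometric doubles of free groups, arXiv:2610.16291.

\bibitem{Wise} D.~T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

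\bibitem{PC} \emph{A real hyperbolic convex cocompact group with a free subgroup without Cannon--Thurston map and another free subgroup with proper conjugation}, preprint, arXiv:2612.12693.

\end{thebibliography}

\end{document}
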